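\documentclass[11pt]{article}
\usepackage{fullpage,amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\eps}{\varepsilon}
\newcommand{\occ}{\mathit{occ}}

\title{String Indexing for Patterns with Many Wildcards}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent We study indexes for a string of length $n$ that report the $\occ$ occurrences of a pattern with $m$ characters and $j$ wildcards. The known string indexes are no faster than a scan of the string, in the worst case, once $j\ge\log n$. We prove the following bounds for any alphabet and any constant $\delta>0$.
\begin{itemize}
\item A linear space index answers queries with $j\le c\log n$ in time $O(m+n^{1-\Omega(1/(c\log^2c))}+n^\delta\occ)$. Linear space was previously known to give $O(m+\sigma^j+\occ)$ for an alphabet of size $\sigma$, and our index retains that bound too.
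\item For at most $k$ wildcards, query time $O(m+T+\occ)$ with $T\le2^k$ is possible in space $n(n/T)^{O(k/\log T)}$. In particular, space $O(n^{1+\delta})$ gives time $O(m+n^{1-\Omega(\delta/c)}+\occ)$. The best previous saving in the exponent, for binary dictionaries, was $1/(c\log^2c)$ [Andoni et al., STOC 2025].
\item On a pointer machine, space $n(n/T)^{\Omega(k/\log T)}$ is necessary, so the trade-off is optimal there up to the constant in the exponent.
\end{itemize}
These bounds hold for $k$ polylogarithmic in $n$, in the parameter ranges stated in the theorems.
\end{abstract}

\section{Introduction}
A \emph{wildcard index} for a string $t$ reports all positions of $t$ at which a query pattern $p$ occurs, where $p$ may contain wildcards $\ast$ that match any character. Let $n$ be the length of $t$ and $\sigma$ the size of its alphabet. Let $m$ and $j$ be the numbers of characters and wildcards in $p$, and let $\occ$ be the number of occurrences. Following Bille, G{\o}rtz, Vildh{\o}j and Vind~\cite{BGVV}, we call an index \emph{$k$-bounded} if it requires $j\le k$, and \emph{unbounded} otherwise.

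Bille et al.\ gave a linear space index with query time $O(m+\sigma^j\log\log n+\occ)$, a time-space trade-off, and an index with linear query time. The searches in the first two, and in their successors, branch at every wildcard. They therefore take time at least $2^j$ in the worst case, which is useless for $j\ge\log n$. This paper is about query times below $2^j$. We show that
\begin{itemize}
\item linear space suffices for polynomially sublinear query time with $O(\log n)$ wildcards over any alphabet, as long as $\occ\le n^{1-\Omega(1)}$;
\item there is a time-space trade-off below $2^k$, with constant time per occurrence, that has a matching pointer machine lower bound.
\end{itemize}

\subsection{Previous Work}
For linear space, the factor $\log\log n$ in the bound of Bille et al.\ was reduced by Lewenstein et al.~\cite{LNV} and removed by Gawrychowski et al.~\cite{GLN}, who obtain $O(m+\sigma^j+\occ)$. Bibbens et al.~\cite{BBM} recently used function inversion to obtain a linear space $k$-mismatch index whose query time does not depend on $\sigma$. It also handles wildcards, if these are replaced by a new character, but it is sublinear only when $k$ is a small fraction of $\log n$.

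With more space, Cole et al.~\cite{CGL} achieve query time $O(m+2^j\log\log n+\occ)$ using $O(n\log^kn)$ words. Kociumaka and Radoszewski~\cite{KR} lowered the space to $O(n\log^{k-1}n)$. The trade-off of Bille et al.\ saves space by raising the base $2$ of the query time.

Times below $2^k$ are known for the \emph{partial match} problem, where the data is a dictionary of $n$ binary strings. For strings of length $c\log n$, which is equivalent to online orthogonal vectors, Chan~\cite{Chan} obtained expected time $n^{1-\Omega(1/(c\log c))}$ in space $O(n^{1+\delta})$. Gajulapalli et al.~\cite{GGKS} gave a deterministic solution. For longer strings and $c\log n$ wildcards, Andoni, Jiang and Weinstein~\cite{AJW} obtained expected time $n^{1-\Omega(1/(c\log^2c))}$, plus the output size, in space $O(n^{1.1})$. They also showed that certain data-independent structures need time $n^{1-O(1/\sqrt c)}$.

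Afshani and Nielsen~\cite{AN} proved pointer machine lower bounds for wildcard indexes. The one relevant here says that query time $O(m+2^{k/2}+\occ)$ requires space $n^{1+\Omega(1/\log k)}$ when $3\sqrt{\log n}\le k=o(\log n/\log\log n)$. Table~\ref{tab} lists the upper bounds.

\begin{table}[t]\centering\footnotesize
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{|l|l|l|l|}
\hline
\textbf{Type}&\textbf{Query Time}&\textbf{Space}&\textbf{Solution}\\\hline
Unbounded&$O(m+\sigma^j\log\log n+\occ)$&$O(n)$&\cite{BGVV}\\
&$O(m+\sigma^j+\occ)$&$O(n)$&\cite{GLN}\\
&$O(m+n^{1-\Omega(1/(c\log^2c))}+n^\delta\occ)$&$O(n)$&\textbf{Theorem~\ref{thm:linear}}\\
&$O(m+n^{1-\Omega(\delta/c)}+\occ)$&$O(n^{1+\delta})$&\textbf{Corollary~\ref{cor:near}}\\\hline
$k$-bounded&$\tilde O\bigl(m+3^k\binom{\log n}{k}^4+\binom{\log n}{k}^2\occ\bigr)$&$O(n)$&\cite{BBM}\\
&$O(m+2^k\log\log n+\occ)$&$O(n\log^{k-1}n)$&\cite{KR}\\
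&$n^{1-\Omega(1/(c\log^2c))}+O(\occ)$, expected&$O(n^{1.1})$&\cite{AJW}, binary dictionary\\
&$O(m+T+\occ)$&$n(n/T)^{O(k/\log T)}$&\textbf{Theorem~\ref{thm:trade}}\\
&$O(m+j+\occ)$&$O(n\sigma^{k^2}\log^k\log n)$&\cite{BGVV}\\
&$O(m+j+\occ)$&$n2^{O(k\sqrt{\log n})}$&\textbf{Corollary~\ref{cor:opt}}\\\hline
\end{tabular}
\caption{Wildcard indexes. Bounds that involve $c$ are for at most $c\log n$ wildcards.}\label{tab}
\end{table}

\subsection{Our Results}
All our queries are deterministic and all bounds are worst case. The first result concerns linear space.

\begin{theorem}\label{thm:linear}
Fix $\delta>0$. Every string of length $n$ has an unbounded wildcard index of size $O(n)$ with the following property. For every $2\le c\le\log n/(\log\log n)^4$, a pattern with $m$ characters and $j\le c\log n$ wildcards is answered in time
\[
O(m+n^{1-\gamma}+n^\delta\occ),\qquad\text{where }\gamma=\Omega\bigl(1/(c\log^2c)\bigr).
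\]
Every pattern is also answered in time $O(m+\sigma^j+\occ)$.
\end{theorem}

The bound $\sigma^j$ is sublinear only for $j<\log_\sigma n$. Theorem~\ref{thm:linear} extends the useful range of linear space to almost $\log^2n$ wildcards, for every alphabet. The index is a collection of ternary search trees~\cite{BS} whose splits are chosen against a set of queries, as in reweighting constructions for range searching~\cite{CW}. Chan~\cite{Chan} earlier used k-d trees in logarithmic dimension. As in~\cite{BBM}, the contents of the nodes are not stored but recovered by function inversion. Our construction enumerates all short patterns, so its preprocessing time is not polynomial.

\begin{theorem}\label{thm:trade}
Let $k=\log^{O(1)}n$, $2^{\sqrt{\log n}}\le T\le n/k$ and $k\ge\log T$. Every string of length $n$ has a $k$-bounded wildcard index of size $n(n/T)^{O(k/\log T)}$ with query time $O(m+T+\occ)$.
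\end{theorem}

From Andoni et al.~\cite{AJW} we take two ideas: comparing the data with a sampled match, and learning wildcard positions from further samples. The latter goes back to Babai, Frankl and Simon~\cite{BFS}. We also use a variant of the random supersets of H{\aa}stad and Wigderson~\cite{HW}, which Bottesch et al.~\cite{BGK} combined with sampling to remove a logarithm from the communication complexity of disjointness under product distributions (see also~\cite{HMST}). The main new step is to truncate each set of mismatches to its first few elements. Truncation can only create false positives, so no occurrence is lost. Alternating it with hashing avoids both logarithmic factors of~\cite{AJW}.

\begin{theorem}\label{thm:lower}
There is a constant $C$ such that the following holds. Let $k=\log^{O(1)}n$, $2^{\sqrt{\log n}}\le T\le n/k^C$ and $k\ge C\log T$. A pointer machine $k$-bounded wildcard index with query time $O(m+T+\occ)$ needs space $n(n/T)^{\Omega(k/\log T)}$ for some string of length $n$ over three letters.
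\end{theorem}

The proof uses the counting method of Chazelle~\cite{Chazelle} and Afshani~\cite{Afshani}, as does~\cite{AN}. The theorem also shows that a linear space pointer machine cannot achieve the bound of Theorem~\ref{thm:linear} with constant time per occurrence, once $c$ is large enough. The two ends of the trade-off are as follows.

\begin{corollary}\label{cor:near}
Fix $0<\delta\le1$. There is an unbounded wildcard index of size $O(n^{1+\delta})$ that, for every $c$ as in Theorem~\ref{thm:linear}, answers patterns with $j\le c\log n$ in time $O(m+n^{1-\Omega(\delta/c)}+\occ)$. For $c$ larger than a constant, the order $\delta/c$ is optimal on a pointer machine.
\end{corollary}

Joining the strings of a dictionary with separators, we get query time $n^{1-\Omega(\delta/c)}$ for online orthogonal vectors in dimension $c\log n$. This improves on the saving $1/(c\log c)$ of~\cite{Chan,GGKS}.

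\begin{corollary}\label{cor:opt}
For $\sqrt{\log n}\le k=\log^{O(1)}n$, there is a $k$-bounded wildcard index of size $n2^{O(k\sqrt{\log n})}$ with query time $O(m+j+\occ)$. For $k\ge C\sqrt{\log n}$, a pointer machine needs space $n2^{\Omega(k\sqrt{\log n})}$ for this query time.
\end{corollary}

In this range, the corollary replaces the factor $\sigma^{k^2}$ of Bille et al.\ by one that is independent of the alphabet and has an exponent linear in $k$.

\section{Preliminaries}
We write $[a]=\{1,\dots,a\}$, take logarithms in base 2, and assume that $n$ is sufficiently large. The upper bounds are for a word RAM whose words hold a character or a pointer. We rename the characters of $t$ to $[\sigma]$, where $\sigma\le n$. A pattern that contains any other character has no occurrences.

Write $p=p_0\ast p_1\ast\dots\ast p_j$, where the \emph{subpatterns} $p_i$ have no wildcards and may be empty. Thus $|p|=m+j$, and we assume $m>0$. A position $x\in[n]$ is an \emph{occurrence} of $p$ if $x+|p|-1\le n$ and $t[x+i-1]=p[i]$ whenever $p[i]\ne\ast$.

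Every index below includes the suffix tree of $t$ with perfect hashing, the suffix array and its inverse, and constant time longest common extension (LCE) queries in both directions. These take $O(n)$ space. In time $O(|p|)$ we find the suffix array interval of every subpattern. We can then \emph{verify} whether a given position is an occurrence of $p$, or of $p_0\ast\dots\ast p_i$, in time $O(j+1)$.

\subsection{Nets}
\begin{lemma}\label{lem:net}
Let $\mathcal R$ be a nonempty collection of subsets of a finite set $X$, and let $0<\eps\le1$. There is a set $N\subseteq X$ of size at most $\eps^{-1}\ln|\mathcal R|+1$ that intersects every member of $\mathcal R$ with more than $\eps|X|$ elements.
\end{lemma}
\begin{proof}
Draw $\lfloor\eps^{-1}\ln|\mathcal R|\rfloor+1$ independent uniform elements. They miss a given such member with probability less than $1/|\mathcal R|$.
\end{proof}

\subsection{Function Inversion}
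\begin{lemma}[Fiat and Naor~\cite{FN}]\label{lem:fn}
Let $g:[N]\to[N]$ be computable in time $\tau$, and let $1\le R\le N^{1/4}$. There is a data structure of size $(N/R)\log^{O(1)}N$ that, given any value in the image of $g$, finds a preimage in time $R^3\tau\log^{O(1)}N$.
\end{lemma}
The preprocessing in~\cite{FN} is randomized, and we fix an outcome that succeeds for all values. We need to report all preimages. The reduction below is standard, and~\cite{ACDI,BBM} give closely related statements.

\begin{lemma}\label{lem:inv}
Let $f$ map $[n]$ to keys of $O(\tau)$ words and be computable in time $O(\tau)$, where $\tau,R\le n^{1/10}$. There is a data structure of size $O(n/R)$ that reports $f^{-1}(y)$, for any key $y$, in time $(R\log n)^{O(1)}\tau\,(1+|f^{-1}(y)|)$.
\end{lemma}
\begin{proof}
For $0\le d\le\lceil\log n\rceil$, let $f_d(x)=(f(x),\lceil x/2^d\rceil)$. This function takes at most $n$ values. A universal hash function into $[4n]$ separates a given one of them from all the others with probability at least $1/2$. Hence there are $O(\log n)$ hash functions $\psi$ such that every value is separated by one of them.

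For each $d$ and $\psi$, apply Lemma~\ref{lem:fn} to $x\mapsto\psi(f_d(\min(x,n)))$ on $[4n]$. Use the parameter $R\log^{O(1)}n$, so that the total space is $O(n/R)$. By trying every $\psi$ for the allotted time and checking the results, we decide whether a given dyadic interval contains a preimage of $y$. A top-down search of the dyadic intervals makes $O((1+|f^{-1}(y)|)\log n)$ such tests.
\end{proof}

\section{Long Patterns}
Both of our indexes deal with long patterns by periodicity. Arguments of this kind are well known, see for example~\cite{BCS,KR}.

\begin{lemma}\label{lem:long}
In $O(n)$ space, any pattern can be answered in time $O(|p|+(j+1)^3n/m+\occ)$.
\end{lemma}
\begin{proof}
Let $P$ be a longest subpattern, let $\ell=|P|\ge m/(j+1)$, and let $\rho$ be the smallest period of $P$. If $\rho>\ell/2$, then $P$ has $O(n/\ell)$ occurrences, and we verify the alignment of $p$ given by each.

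Suppose $\rho\le\ell/2$. A \emph{run} is a maximal fragment $t[\alpha,\beta]$ that has period $\rho$ and contains an occurrence of $P$. Each occurrence of $P$ lies in exactly one run, and those in a run form a progression with difference $\rho$. Distinct runs overlap in fewer than $\rho$ positions, so there are $O(n/\ell)$ runs. Let $P'$ be $P$ extended periodically by $\rho$ characters. The last occurrences of $P$ in the runs are exactly the occurrences of $P$ that are not occurrences of $P'$. We list them as the difference of two suffix array intervals, and find the ends of each run with two LCE queries.

Extend the period of $P$ over all of $p$, and call a character of $p$ a \emph{break} if it disagrees with the extension. Let $E$ consist of the positions of the wildcards and of the nearest break on each side of $P$. Fix a run $t[\alpha,\beta]$, and consider the alignments of $p$ that place $P$ on one of its occurrences in this run.

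The alignments that lie entirely inside the run form a progression. They are all occurrences if $p$ has no break, and otherwise none is. Any other occurrence covers $\alpha-1$ or $\beta+1$. The character of $t$ there disagrees with the extension, so it is aligned with a wildcard or a break. If it is a break, it is the nearest one on that side, since a nearer break would fall inside the run and mismatch. It is therefore aligned with a position in $E$. This leaves at most $2|E|\le2j+4$ alignments, which we deduplicate and verify in time $O((j+1)^2)$.
\end{proof}

\section{Many Wildcards in Linear Space}
We now prove Theorem~\ref{thm:linear}. We may assume $\delta\le1/2$. It suffices to handle the $O(\log\log n)$ values of $c$ for which $k=c\log n$ is a power of two, each with $O(n/\log n)$ words in addition to the shared structures of Section~2.

Fix such a $k$. For a small constant $\xi>0$ that depends only on $\delta$, set
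\[
s=\Bigl\lfloor\frac{\xi\log n}{\log c}\Bigr\rfloor,\qquad u=\frac{s^2}{4k},\qquad L=\lfloor2^{\xi u}\rfloor,\qquad D=2^s\sum_{i\le s}\binom{2k}{i}.
\]
Then $D\le(4ek/s)^s\le n^{O(\xi\log(1/\xi))}$ and $L\le2^u\le2^s\le D$. Moreover $u=\Theta(\xi^2\log n/(c\log^2c))$, which is $\Omega((\log\log n)^2)$. So $L$ exceeds every fixed power of $\log n$, and hence of $k$. A pattern longer than $L$ is answered by Lemma~\ref{lem:long} in time $O(m+n/\sqrt L+\occ)$. We treat each length $\ell\le L$ separately.

\subsection{Search Trees}
In a \emph{search tree}, each node $v$ has a set $X_v$ of positions and a set $C_v$ of \emph{free} coordinates. At the root these are $[n-\ell+1]$ and $[\ell]$. An internal node $v$ is labeled by a coordinate $i\in C_v$ and a character $a$. It has three children $v_<$, $v_=$ and $v_>$, and distributes each $x\in X_v$ by comparing $t[x+i-1]$ with $a$. The child $v_=$ has free coordinates $C_v\setminus\{i\}$, while the other two keep $C_v$. We call the edges to $v_<$ and $v_>$ \emph{side edges}.

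The search for a pattern $p$ of length $\ell$ starts at the root. When it visits $v$, there are two cases.
\begin{enumerate}
\item If $p$ has at most $s$ characters at coordinates in $C_v$, then $p$ is \emph{resolved} at $v$, and this branch of the search ends.
\item Otherwise $p$ is \emph{active} at $v$. If $v$ is internal with label $(i,a)$, the search continues in the child given by comparing $p[i]$ with $a$, or in all three children if $p[i]=\ast$.
\end{enumerate}
Every occurrence of $p$ belongs to $X_v$ for exactly one node $v$ at which a branch ends. Also, if $v$ is visited, every $x\in X_v$ matches $p$ at all coordinates outside $C_v$. The \emph{cost} of $p$ is the sum of $|X_v|$ over the leaves at which $p$ is active.

\begin{lemma}\label{lem:tree}
Let $\mathcal Q$ be a nonempty set of patterns of length $\ell$ with at most $k$ wildcards. There is a search tree of depth at most $L+s$, with at most $4D^4$ nodes, in which at least half of the patterns in $\mathcal Q$ have cost at most $2^{1-u}n$.
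\end{lemma}
\begin{proof}
We build the tree from the root. Let $\mathcal Q_v$ be the set of patterns in $\mathcal Q$ that are active at $v$. If $|\mathcal Q_v|\le2^{-u}|\mathcal Q|$, make $v$ a leaf.

Otherwise, note that each pattern in $\mathcal Q_v$ has more than $s$ characters and at most $k$ wildcards in $C_v$. Its characters thus occupy at least a fraction $s/(2k)$ of $C_v$. By averaging, some $i\in C_v$ holds a character in at least a fraction $s/(2k)$ of the patterns in $\mathcal Q_v$. Let $a$ be a median of these characters, and label $v$ by $(i,a)$. At least half of these patterns avoid $v_<$, and at least half avoid $v_>$. Hence
\[
|\mathcal Q_{v_<}|,\ |\mathcal Q_{v_>}|\le\Bigl(1-\frac{s}{4k}\Bigr)|\mathcal Q_v|.
\]
Since $(1-s/(4k))^s\le2^{-u}$, a path from the root has at most $s$ side edges. Every other edge removes a free coordinate, so the depth is at most $L+s$.

Next we count the nodes visited by one pattern $p\in\mathcal Q$. On the path to a visited node, record the edge taken at each node that tests a wildcard of $p$. This gives a word over $\{<,=,>\}$ with at most $s$ side symbols. It has at most $k$ symbols $=$, because each of them removes a wildcard from the free coordinates. Pad the word with $=$ to length $k+s\le2k$. There are at most $D$ padded words, and a visited node is determined by its padded word and its depth. So $p$ visits at most $(L+s+1)D\le D^3$ nodes.

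Each internal node is visited by more than $2^{-u}|\mathcal Q|$ patterns. There are therefore at most $2^uD^3\le D^4$ internal nodes, and at most $4D^4$ nodes. Finally, the sets $X_v$ of the leaves are disjoint, so the costs of the patterns in $\mathcal Q$ add up to
\[
\sum_{\text{leaves }v}|\mathcal Q_v|\,|X_v|\le2^{-u}|\mathcal Q|\,n.
\]
Markov's inequality completes the proof.
\end{proof}

\subsection{Obtaining the Index}
For each $\ell\le L$, start with the set $\mathcal Q$ of all patterns of length $\ell$ with at most $k$ wildcards. Build the tree of Lemma~\ref{lem:tree}, remove from $\mathcal Q$ the patterns of cost at most $2^{1-u}n$, and repeat until $\mathcal Q$ is empty. Initially $|\mathcal Q|\le(n+1)^L$, so we build at most $L^3$ trees over all lengths. Every pattern of length at most $L$ with at most $k$ wildcards has cost at most $2^{1-u}n$ in one of them.

We store the trees, with $C_v$ and the number $|X_v|$ at each node, in $D^{O(1)}$ words. The sets $X_v$ are not stored. Instead, we apply Lemma~\ref{lem:inv} to two kinds of functions. Each can be evaluated in time $O(L)$ by walking down a tree, and each has a dummy value where it is otherwise undefined.
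\begin{enumerate}
\item For each tree, the function that maps $x$ to the leaf $v$ with $x\in X_v$. There are at most $L^3$ of these, and we use $R=L^4$.
\item For each node $v$ with $|C_v|\le2k$ and each $J\subseteq C_v$ with $|J|\le s$, the function $f_{v,J}$ that maps $x\in X_v$ to $(t[x+i-1])_{i\in J}$. There are at most $4D^8$ of these, and we use $R=D^9$.
\end{enumerate}
For small $\xi$, the total space is $O(n/L+n/D)+D^{O(1)}=O(n/\log n)$.

To answer $p$, we search all trees for length $|p|$ in time $D^{O(1)}$, and select one in which $p$ has least cost. Suppose that $p$ is resolved at a node $v$ of this tree, and let $J\subseteq C_v$ be the free coordinates that hold characters of $p$. Then $|J|\le s$ and $|C_v|\le k+s$. The occurrences of $p$ in $X_v$ are exactly the preimages of $(p[i])_{i\in J}$ under $f_{v,J}$. Reporting them for all such nodes takes time $D^{O(1)}(1+\occ)$. For each leaf $v$ at which $p$ is active, we list $X_v$ by inverting the function of the first kind, and verify its elements. This takes time $L^{O(1)}(D^4+2^{1-u}n)$ in total.

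The exponents hidden in $D^{O(1)}$ and $L^{O(1)}$ are absolute constants. For small enough $\xi$, we thus have $D^{O(1)}\le n^\delta$ and $L^{O(1)}\le2^{u/2}$, and the query time is $O(m+n2^{-u/2}+n^\delta(1+\occ))$. Together with the bound for long patterns, this gives $\gamma=\Omega(u/\log n)=\Omega(1/(c\log^2c))$.

Finally, we add the linear space index of Gawrychowski et al.~\cite{GLN}, whose query time is $O(m+\sigma^j+\occ)$ for every $j$. We interleave the two searches and return the output of the first to finish. Theorem~\ref{thm:linear} follows.

\section{A Time-Space Trade-Off Below $2^k$}\label{sec:trade}
This section proves Theorem~\ref{thm:trade}. We first solve a problem about sets and then reduce pattern matching to it. Throughout, $L\le n$, $0<\eps\le1$ and $\nu=\lceil4\eps^{-1}k\log n\rceil$.

\subsection{Subset Queries}
A \emph{family} is a set $F\subseteq[n]$ of labels, together with a set $A_x\subseteq[L]$ for each $x\in F$. The label $x$ is \emph{contained} in $W\subseteq[L]$ if $A_x\subseteq W$. Our data structure stores lists of labels, in which some entries are \emph{marked}. An \emph{answer} for $W$ is a collection of pointers to nonempty stored lists such that
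\begin{enumerate}
\item every label contained in $W$ appears in the lists, and no label appears twice;
\item every unmarked entry is contained in $W$.
\end{enumerate}
If an answer has at most $\mu$ marked entries, then testing its first $\mu+1$ entries either finds a label contained in $W$ or shows that there is none.

\begin{lemma}\label{lem:subset}
Let $h\le k$ be powers of two. For every family $F$, there is a data structure of size $L|F|\,\nu^{O(k/h)}$ that, given $W\subseteq[L]$ with $|W|\le k$, returns an answer with at most $\eps|F|\log k$ marked entries in time $2^{O(h+\log^2k)}\log^{O(1)}n$.
\end{lemma}
\begin{proof}
Let $k_i=k/4^i$, $h_i=\lceil h/2^i\rceil$ and $r_i=\lfloor k_i/h_i\rfloor$. Let $I$ be the least $i\ge0$ with $k_i\le8h$. Then $I\le\log k$, and for $i<I$ we have $k_{i+1}\ge4h\ge4h_i$ and $r_i\ge1$. Also,
\begin{equation}\label{eq:sums}
\sum_{i<I}r_i\le2k/h,\qquad\sum_{i<I}h_i\le2h+I.
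\end{equation}
For $i=I,I-1,\dots,0$ we define a structure $\mathcal D_i(F)$. It accepts queries with $|W|\le k_i$ and returns answers with at most $(I-i)\eps|F|$ marked entries. The structure of the lemma is $\mathcal D_0(F)$.

\paragraph{The base.} $\mathcal D_I(F)$ is a trie of the sets $A_x$, each written in increasing order. A node lists, unmarked, the labels whose sets end there. A query visits only the nodes that spell subsets of $W$, of which there are at most $2^{8h}$.

\paragraph{Hashing.} Let $i<I$. We first define a structure $\mathcal E_i(G)$ for families $G$ whose sets have at most $h_i$ elements. Call a function $g:[L]\to[2^8h_i]$ \emph{good} for $W$ if $|W\cap g^{-1}(Y)|\le k_{i+1}$ for every set $Y$ of at most $h_i$ values. There are at most $(2^8e)^{h_i}\le2^{10h_i}$ such sets $Y$. If $|W|\le k_i$, a uniformly random $g$ fails to be good with probability at most
\[
2^{10h_i}\cdot2^{k_i}\cdot2^{-8k_{i+1}}=2^{10h_i-4k_{i+1}}\le1/2.
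\]
There are at most $(n+1)^k$ sets $W$, so some collection of at most $2k\log n\le\nu$ functions contains a good one for every $W$. We store these functions as tables.

For each stored $g$, partition $G$ into the classes $G_Y=\{x:g(A_x)=Y\}$, and store $\mathcal D_{i+1}(G_Y)$ for every nonempty class. A query first finds a good $g$, testing each function by adding up the $h_i$ largest numbers $|W\cap g^{-1}(y)|$. It then queries every class $G_Y$ with $W\cap g^{-1}(Y)$, and returns the union of the answers. This is an answer for $W$, because $A_x\subseteq g^{-1}(Y)$ for $x\in G_Y$. It has at most $(I-i-1)\eps|G|$ marked entries.

\paragraph{Truncation.} We now define $\mathcal D_i(F)$. For a set $V\subseteq[L]$, the \emph{head} $H_V(x)$ consists of the $h_i$ smallest elements of $A_x\setminus V$. If $A_x\setminus V$ has fewer than $h_i$ elements, the head is all of it. A head is \emph{full} if it has $h_i$ elements. Whenever $V\subseteq W$,
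\begin{equation}\label{eq:head}
A_x\subseteq W\text{ implies }H_V(x)\subseteq W,\text{ and the converse holds if $H_V(x)$ is not full.}
\end{equation}
By Lemma~\ref{lem:net}, there is a set $N_V$ of at most $\nu$ labels with full heads that has the following property for every $W$ with $|W|\le k_i$. If more than $\eps|F|$ labels have a full head inside $W$, then some label of $N_V$ has its head inside $W$.

$\mathcal D_i(F)$ is a tree of depth at most $r_i$ whose nodes carry sets $V$, with $V=\emptyset$ at the root. A node of depth less than $r_i$ has one child for each $x\in N_V$, carrying $V\cup H_V(x)$. Each node stores the heads and two separate structures:
\begin{itemize}
\item the \emph{net structure}, which is $\mathcal E_i$ for the heads of the labels in $N_V$;
\item the \emph{main structure}, which is $\mathcal E_i$ for the heads of all labels in $F$. In the lists that it can return, we also mark every label whose head is full.
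\end{itemize}

A query starts at the root and maintains $V\subseteq W$. It queries the net structure with $W$ and tests the first $\eps\nu I+1$ entries, looking for $x\in N_V$ with $H_V(x)\subseteq W$. If there is such an $x$, the query moves to the child for $x$. Each move adds $h_i$ new elements of $W$ to $V$, so at most $r_i$ moves are possible and the child always exists. If there is no such $x$, the query returns the answer of the main structure for $W$.

By \eqref{eq:head}, this is an answer for the original sets. At most $(I-i-1)\eps|F|$ of its entries were marked by $\mathcal E_i$. Every other marked entry has a full head inside $W$. No label of $N_V$ has its head inside $W$, so there are at most $\eps|F|$ such entries. This gives the claimed bound $(I-i)\eps|F|$.

\paragraph{Space and time.} The base uses $O(L)$ words per label. For $i<I$, the tree of $\mathcal D_i$ has at most $(\nu+1)^{r_i}$ nodes. At each of them, a label enters at most $2\nu$ structures $\mathcal D_{i+1}$. Level $i$ therefore multiplies the space per label by $\nu^{O(r_i)}$, and \eqref{eq:sums} gives the space bound.

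Let $Q_i$ be the query time of $\mathcal D_i$. A query makes at most $r_i+2$ calls to structures $\mathcal E_i$, each of which has at most $2^{10h_i}$ classes. Since $\eps\nu=O(k\log n)$,
\[
Q_I\le2^{8h}(k\log n)^{O(1)},\qquad Q_i\le(r_i+2)\,2^{10h_i}\bigl(Q_{i+1}+(k\log n)^{O(1)}\bigr).
\]
The time bound follows from \eqref{eq:sums}, $r_i\le k$ and $I\le\log k$.
\end{proof}

\subsection{Obtaining the Index}
Round $k$ up to a power of two, and set
\[
\eps=\frac{T}{k^2n},\qquad L=\min\bigl(n,\lceil k^5n/T\rceil\bigr).
\]
The hypotheses give $\log n\le k^2$ and $k\le2n/T$, so $L$ and $\nu$ are at most $(n/T)^{O(1)}$. They also give $\log^2k+\log\log n=o(\log T)$. We can therefore choose a power of two $h=\Theta(\log T)$, with $h\le k$, for which the query time in Lemma~\ref{lem:subset} is at most $\sqrt T$. A pattern longer than $L$ is either longer than $t$ or is answered by Lemma~\ref{lem:long} in time $O(m+T+\occ)$. From now on, $|p|\le L$.

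A pattern that occurs in $t$ is determined by one occurrence, its length and its wildcard positions. So at most $(n+1)^{k+2}$ patterns with at most $k$ wildcards occur. By Lemma~\ref{lem:net}, there is a nonempty set $N\subseteq[n]$ of size at most $\nu$ that contains an occurrence of every such pattern with more than $\eps n$ occurrences.

Let $t[z]$ be a new character for $z>n$. For $y\in N$, an integer $a\ge0$ and a string $P$ with $a+|P|\le L$, let $F(y,a,P)$ be the family of all occurrences $x$ of the pattern $\ast^aP$, with the sets
\[
A_x=\{i\in[a]:t[x+i-1]\ne t[y+i-1]\}.
\]
Let $q$ be a pattern of length $a$ with wildcard positions $W$. We say that $y$ \emph{agrees} with $q$ if $t[y+i-1]=q[i]$ for all $i\in[a]\setminus W$. In that case,
\begin{equation}\label{eq:pivot}
x\text{ is an occurrence of }qP\iff x\in F(y,a,P)\text{ and }A_x\subseteq W.
\end{equation}

We store the structure of Lemma~\ref{lem:subset} for every nonempty family $F(y,a,P)$, and for its restriction to $N$. These structures are found by binary search on $y$, $a$, $|P|$ and the suffix array interval of $P$. For fixed $y$, $a$ and $|P|$ the families are disjoint. The space is therefore
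\[
\nu(L+1)^2\cdot Ln\,\nu^{O(k/h)}=n(n/T)^{O(k/\log T)}.
\]

A query runs in steps $i=0,\dots,j$. At step $i$ it holds a position $y\in N$ that agrees with $q=p_0\ast\dots\ast p_{i-1}\ast$. At step $0$ the pattern $q$ is empty, and any $y$ will do. Let $W$ be the wildcard positions of $q$, and let $F=F(y,|q|,p_i)$.
\begin{itemize}
\item If $i<j$, query $F\cap N$ with $W$ and verify the first $\eps\nu\log k+1$ entries. By \eqref{eq:pivot}, this finds an occurrence of $qp_i$ in $N$ if there is one. That occurrence becomes the new $y$, and we go to the next step.

If there is none, then $qp_i$ has at most $\eps n$ occurrences. We query $F$ with $W$. The answer has at most $\eps n(1+\log k)$ entries and includes every occurrence of $p$. We verify all of them against $p$ and stop.
\item If $i=j$, then $qp_i=p$. We query $F$ with $W$, report the unmarked entries directly, and verify the marked ones, of which there are at most $\eps n\log k$.
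\end{itemize}
The steps take time $\sqrt T(k\log n)^{O(1)}=O(T)$ in total. The final verifications take time $O(k\cdot\eps n\log k)=O(T)$, and each unmarked entry that is reported directly takes constant time. Theorem~\ref{thm:trade} follows.

The nets and hash functions can be drawn at random. Enlarging each sample by a factor $(k\log n)^{O(1)}$ changes none of the bounds, and makes all samples succeed with high probability. This index can thus be built by a Monte Carlo algorithm in time polynomial in its size.

\section{A Pointer Machine Lower Bound}
We use the same model as~\cite{AN}. An index is a rooted directed graph with $S$ nodes and out-degree at most two. Each node holds at most one position of $t$. A query explores the graph from the root and must visit, for each occurrence, a node that holds it. The query time is the number of visited nodes, and all other computation is free.

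The index of Theorem~\ref{thm:trade} fits this model. Its lists can be linked, and each of the at most $\sqrt T$ lists of an answer can be reached through a binary tree in $O(k\log n)$ steps. For long patterns, we link the positions of $t$ with step $\rho$ for each $\rho\le L$. The output of Lemma~\ref{lem:long} then consists of $O(k^2n/L)$ single positions and linked progressions, each reached in $O(\log n)$ steps.

\subsection{The Hard String}
We now prove Theorem~\ref{thm:lower}. Let
\[
u=\log(n/T),\quad r=\lceil\log T\rceil+3,\quad\phi=2^{-u/(2r)},\quad B=\Bigl\lfloor\frac{k}{4r\phi}\Bigr\rfloor,\quad M=\lceil4T\phi^{-r}\rceil,\quad z=\Bigl\lfloor\frac{\phi rB}{4}\Bigr\rfloor.
\]
For large $C$ we have $k\ge8r$. It follows that $k/8\le\phi rB\le k/4$ and $z\ge\phi rB/8\ge k/64$. A \emph{transversal} is a subset of $U=[r]\times[B]$ with exactly one element in each of the $r$ rows.

\begin{lemma}\label{lem:hard}
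Let $\ell=\lfloor(z/r)\log(8e/\phi)\rfloor+1$. There are transversals $A_1,\dots,A_M$ such that the union of any $\ell$ of them has more than $z$ elements.
\end{lemma}
\begin{proof}
Choose them independently and uniformly. By the inequality of arithmetic and geometric means, a fixed set of $z$ elements contains $A_1$ with probability at most $(z/(rB))^r\le(\phi/4)^r$. Moreover, $M(\phi/4)^r\le5T4^{-r}\le2^{-r}$. The probability that some set of $z$ elements contains $\ell$ of the transversals is therefore at most
\[
\binom{rB}{z}2^{-r\ell}\le(8e/\phi)^z\,2^{-r\ell}<1.\qedhere
\]
\end{proof}

The string $t$ has one block for each $A_x$, consisting of the letter $\#$ followed by the characteristic vector of $A_x$. A block has length $rB+1\le k2^{u/(2r)}$. The blocks thus have total length at most $5n2^{-u/2}\cdot k2^{u/(2r)}$, which is at most $n$ because $2^u\ge k^C$. We pad $t$ with zeros to length $n$.

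For $W\subseteq U$, the pattern $p_W$ consists of $\#$ followed by $rB$ symbols, with wildcards at the elements of $W$ and zeros elsewhere. Its occurrences are the starts of the blocks with $A_x\subseteq W$. Since $\log^2T\ge\log n$, we have $u/(2r)\le\frac12\log T$, and hence $|p_W|\le k\sqrt T\le T$. Note also that $\ell=O(k\log n)\le T$.

\subsection{Counting Small Subtrees}
Put each element of $U$ into $W$ independently with probability $\phi$. Call $W$ \emph{good} if $|W|\le k$ and $p_W$ has at least $T$ occurrences. The event $A_x\subseteq W$ has probability $\phi^r$. Given this event, the expectation of $|W|$ is at most $r+\phi rB\le k/2$, so $|W|\le k$ with probability at least $1/2$. Thus $\mathbb E[\occ\cdot\mathbf 1_{|W|\le k}]\ge M\phi^r/2\ge2T$. Outcomes with fewer than $T$ occurrences contribute at most $T$, so
\begin{equation}\label{eq:good}
\mathbb E[\occ\cdot\mathbf 1_{W\text{ good}}]\ge T.
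\end{equation}

For good $W$, the query visits at most $c_0\occ$ nodes, where $c_0$ is a constant integer. Let $\Lambda=8c_0\ell+1$. Call a set of $\ell$ block starts \emph{cheap} if the graph has a directed subtree with at most $\Lambda$ nodes that holds all of them. Such a subtree is described by its root and two bits per node. Hence there are at most $S\,4^\Lambda2^\Lambda$ cheap sets. By Lemma~\ref{lem:hard}, each of them is included in the output of $p_W$ with probability at most $\phi^z$.

Now fix a good $W$. Take a directed spanning tree of the visited nodes, and select one node for each occurrence. A depth-first tour of the tree has at most $2c_0\occ$ steps. In order of first visit, the selected nodes form $\lfloor\occ/\ell\rfloor\ge\occ/(2\ell)$ consecutive groups of size $\ell$, which span disjoint portions of the tour. At least half of these portions have at most $8c_0\ell$ steps. So the output includes at least $\occ/(4\ell)$ cheap sets. Taking expectations and using \eqref{eq:good},
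\[
S\,8^\Lambda\phi^z\ge\frac{T}{4\ell},\qquad\text{and so}\qquad\log\frac Sn\ge\frac{zu}{2r}-u-O(\ell).
\]
We have $\ell\le1+5z/r+zu/(2r^2)$. This is $o(zu/r)$, because $z\ge r/8$ and both $u$ and $r$ tend to infinity. For large $C$ we also have $z/(2r)\ge k/(128r)\ge4$. Hence $\log(S/n)=\Omega(ku/r)=\Omega(k\log(n/T)/\log T)$, and Theorem~\ref{thm:lower} follows.

\section{Near-Linear Space and Linear Query Time}
\begin{proof}[Proof of Corollary~\ref{cor:near}]
For each power of two $k=c\log n$ in the range, apply Theorem~\ref{thm:trade} with $T=n^{1-\xi\delta/c}$, where $\xi$ is a small absolute constant. The hypotheses hold, since $n/T\ge2^{\Omega((\log\log n)^4)}\ge k$. Each of these $O(\log\log n)$ indexes has size $n^{1+O(\xi\delta)}\le n^{1+\delta/2}$. A pattern with more wildcards is answered by verifying every position.

Conversely, let $K$ be a large absolute constant and let $c\ge\max(C,2K)$. Theorem~\ref{thm:lower} with $T=n^{1-K\delta/c}$ gives space $n^{1+\Omega(K\delta)}$, which exceeds $O(n^{1+\delta})$.
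\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:opt}]
As in~\cite{BGVV}, we use a separate index for short patterns. Let $T=2^{\sqrt{\log n}}$. Theorem~\ref{thm:trade} answers patterns of length at least $T$ in time $O(m+j+\occ)$, using space $n\cdot n^{O(k/\sqrt{\log n})}$. Every shorter pattern that occurs in $t$ and has at most $k$ wildcards is stored in a trie, with its list of occurrences, treating $\ast$ as an ordinary letter. This takes space $O(n(T+1)^{k+2})$. Both space bounds are $n2^{O(k\sqrt{\log n})}$. The lower bound is Theorem~\ref{thm:lower} with the same $T$.
\end{proof}

\section{Conclusion}
We have shown that linear space supports sublinear queries with far more than $\log_\sigma n$ wildcards. In the range of Theorem~\ref{thm:lower}, we have also determined the space that a pointer machine needs for query time $O(m+T+\occ)$, up to a constant in the exponent.

The linear space result is not known to be tight. It loses a factor $\log^2c$ against Corollary~\ref{cor:near}, and we do not know how to build its index in polynomial time. Our lower bound relies on patterns with many occurrences. It leaves open whether deciding if a pattern occurs at all can be done with a saving larger than $1/c$ in the exponent, and it does not apply to the word RAM.

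\end{document}
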